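# Resonances and Closed Orbits in Random Riemannian Geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We let a smooth Gaussian field act on a hyperbolic flow, either as the conformal weight of a negatively curved metric or as a time change of an arbitrary transitive Anosov flow. How far to the right do the high-frequency resonances of the random flow reach? We prove that, almost surely and in every dimension, the answer is the pressure value conjectured for generic systems by Dolgopyat–Pollicott and Faure–Weich. The Ruelle zeta function almost surely satisfies an asymptotic Riemann hypothesis, and the prime orbit theorem holds with a square-root error term. It also follows that exponential mixing is $C^\infty$-dense among transitive Anosov flows.

*MSC2020:* Primary 37C30; secondary 37D20, 37A25, 60G15, 53C22.

*Keywords:* Gaussian fields, Anosov flows, Pollicott–Ruelle resonances, essential spectral gap, prime geodesic theorem, exponential mixing.

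**Contents.** 1. Introduction. 2. The Anosov Flow. 3. The Gaussian Field. 4. Random Orbits. 5. Moment Inequalities for Orbit Sums. 6. Resonances: Gap, Sharpness and Applications.

## 1. Introduction

### 1.1. Random Anosov Flows

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$. Let $(e_j)$ be an orthonormal basis of real eigenfunctions of $-\Delta$ with eigenvalues $\lambda_j$, and let $\xi_j^\bullet$ be independent standard normal variables. We consider the field

$$h^\bullet=\sum_{j\ge0}\frac{\xi_j^\bullet\,e_j}{(1+\lambda_j/2)^{s_j/2}}.$$

For constant order $s_j=s$, this is the Fractional Gaussian Field that Dello Schiavo, Kopfer and Sturm [DKS] use to define the random geometry $(M,e^{2h^\bullet}g)$. We apply their construction to hyperbolic dynamics. To obtain smooth flows we let the order grow slowly:

$$0\le s_j\to\infty,\qquad s_j=O(\lambda_j^\delta)\quad\text{for every }\delta>0. \tag{1.1}$$

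An example is $s_j=\log(2+\lambda_j)$. The field is then almost surely smooth, and its law has full support in $C^\infty(M)$.

A function $h$ defines a flow $\varphi_t$ with generator $X_h$ on a closed manifold $\mathcal M$ in either of two ways.

- **(G) Conformal change.** Here $\mathcal M=SM$, and $\varphi_t$ is the geodesic flow of $e^{2h}g$, the unit tangent bundles being identified by scaling. We call $h$ *admissible* if $e^{2h}g$ has negative sectional curvature.
- **(T) Time change.** Here $\mathcal M=M$ carries a smooth transitive Anosov vector field $X_0$, and $X_h=e^{-h}X_0$. Every smooth $h$ is admissible.

For admissible $h$, let $P$ denote the topological pressure of the flow, $\kappa=P(0)$ its entropy, and

$$J(x,t)=|\det d\varphi_t|_{E^u(x)}|=\exp\int_0^t\Upsilon(\varphi_{t'}x)\,dt'$$

its unstable Jacobian. All of these depend on $h$.

For real $V\in C^\infty(\mathcal M)$, the resolvent $(z-X_h-V)^{-1}$ continues meromorphically from a right half-plane to $\mathbb C$, as an operator from $C^\infty$ to $\mathcal D'$. Its poles are the *Pollicott–Ruelle resonances*. Put

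$$\beta_{\rm ess}(V)=\inf\{\beta:\ \text{only finitely many resonances have }\operatorname{Re}z>\beta\}.$$

All theorems below hold in both models. "Almost surely" always means almost surely on the event that $h^\bullet$ is admissible.

**Theorem 1.1.** *For every real $V\in C^\infty(\mathcal M)$, almost surely*

$$\beta_{\rm ess}(V)=\tfrac12P(2V-2\Upsilon).$$

### 1.2. The Zeta Function and Closed Orbits

Let $\zeta(z)=\prod(1-e^{-z\ell})^{-1}$, where $\ell$ runs over the periods of the primitive closed orbits. This function is meromorphic on $\mathbb C$ [GLP, DZ, BS].

**Theorem 1.2.** *Almost surely, for every $\varepsilon>0$, the set of zeros and poles of $\zeta$ is finite in $\{\operatorname{Re}z>\kappa/2+\varepsilon\}$ and infinite in $\{\operatorname{Re}z>\kappa/2-\varepsilon\}$.*

Let $m(\rho)$ be the order of $\rho$ as a pole of $\zeta$, counted negatively at zeros. Let $\Pi(t)$ be the number of primitive closed orbits of period at most $t$. Let $\Psi(t)$ be the sum of the primitive periods of all closed orbits, iterates included, of period at most $t$.

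**Theorem 1.3.** *Almost surely, for every $\beta>\kappa/2$,*

$$\Psi(t)=\sum_{\operatorname{Re}\rho>\beta}m(\rho)\frac{e^{\rho t}}{\rho}+O(e^{\beta t}),\qquad \Pi(t)=\sum_{\operatorname{Re}\rho>\beta}m(\rho)\int_1^t\frac{e^{\rho u}}u\,du+O(e^{\beta t}),$$

*and the sums are finite. For no $\beta<\kappa/2$ is $\Psi$ a finite sum of exponentials plus $O(e^{\beta t})$.*

### 1.3. Decay of Correlations

Let $\mathsf m$ be the SRB measure of the flow. Since $P(-\Upsilon)=0$ and $\Upsilon$ has uniformly positive averages, $P(-2\Upsilon)<0$.

**Theorem 1.4.** *Almost surely, for every $\beta>\frac12P(-2\Upsilon)$ there is $p$ such that, for smooth $u,v$ and $t\ge0$,*

$$\int (u\circ\varphi_t)\,v\,d\mathsf m=\mathsf m(u)\mathsf m(v)+\sum_\rho e^{\rho t}c_\rho(u,v;t)+O\big(e^{\beta t}\|u\|_{C^p}\|v\|_{C^p}\big).$$

*The sum runs over finitely many resonances with $\operatorname{Re}\rho<0$, and the $c_\rho$ are continuous bilinear forms depending polynomially on $t$.*

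Because the field has full support, we obtain the following.

**Corollary 1.5.** *In every dimension, each smooth transitive Anosov flow is a $C^\infty$-limit of time changes of itself that mix exponentially with respect to their SRB measures.*

**Remark 1.6.** (a) The identity in Theorem 1.1 was conjectured for generic hyperbolic systems by Faure and Weich [FW], who trace it to Dolgopyat and Pollicott [DP] and prove weaker upper bounds for partially expanding maps. Its counterpart for convex co-compact hyperbolic surfaces is the Jakobson–Naud conjecture [JN]. For contact flows, the known upper bound for $\beta_{\rm ess}(V)$ is the maximal ergodic average of $V-\Upsilon/2$ [FT]; see also [NZ]. By Ruelle's inequality, that bound is never below the conjectured value. Weaker lower bounds are given in [JZ] and in Naud's appendix to it.

(b) On closed hyperbolic surfaces the classical error exponent in the prime geodesic theorem is $3\kappa/4$ [Ra], and $\kappa/2+\varepsilon$ is expected. In variable curvature, error terms with a small power saving are due to Pollicott–Sharp [PS], Giulietti–Liverani–Pollicott [GLP] and Stoyanov [St]. For generic expanding semiflows, Tsujii [Ts] obtained an explicit exponent, which is at least $3\kappa/4$.

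(c) The Bowen–Ruelle conjecture predicts that mixing Anosov flows mix exponentially. This is known under regularity and non-integrability conditions on the invariant foliations [Do, BW], for contact flows [Li], and in dimension three [TZ]. In general dimension, superpolynomial mixing holds on an open dense set [FMT]. To our knowledge, smooth density of exponential mixing was open.

(d) The work closest to ours in method is that of Gossart [Go], who studies flat traces of a partially expanding map with a Gaussian roof function. Random phases along trajectories, with perturbations depending on the frequency, also appear in [IV, Moy].

(e) Our statements are almost sure. They do not decide the conjectures for an individual flow, such as one of constant curvature, and we make no claim of openness.

### 1.4. The Noise Distance Between Orbits

In [DKS], the noise distance between two points is the standard deviation of $h^\bullet(x)-h^\bullet(y)$, and it is estimated through the heat kernel. We use the same quantity for orbits, replacing point values by orbit integrals. These integrals are the first variations of the orbit lengths.

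At frequency $e^{\delta T}$, two orbits of length $T$ contribute uncorrelated phases unless their noise distance is exponentially small. In that case each is pieced together from long segments of the other, so an orbit has only $e^{o(T)}$ such partners. This justifies Berry's diagonal approximation [Be], on the exponential scale, at every multiple of the Ehrenfest time. A matrix version of the mollifier argument from the theory of the Riemann zeta function [Ti, Ch. IX] then excludes resonances. Sharpness follows from a fourth moment.

## 2. The Anosov Flow

In this section the flow is fixed, $X$ is its generator, and $d=\dim\mathcal M$. Standard facts on hyperbolic flows and pressure are taken from [BR, FH, PP].

**Notation 2.1.** Constants $c,C>0$ may change from line to line, and $\asymp$ means equality up to bounded factors. We fix $0\le\chi\in C_c^\infty(-1,1)$ with $\sum_{k\in\mathbb Z}\chi(t-k)=1$. A closed orbit $\alpha$, possibly iterated, has period $\ell_\alpha$, primitive period $\ell_\alpha^\#$ and linearized Poincaré map $\mathcal P_\alpha$.

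### 2.1. Transfer Operators and Traces

We treat two cases in parallel.

- In the *scalar case*, $\mathbf X=X+V$ and $\psi=V-\Upsilon$.
- In the *zeta case*, $\mathbf X$ is one of the Lie derivatives $\mathbf X_i$ on $\Lambda^iT^*\mathcal M\otimes o(E^u)$, $0\le i\le d$, and $\psi=0$. Here $o(E^u)$ is the flat orientation bundle.

In both cases we put $\gamma=\frac12P(2\psi)$. We have $(e^{t\mathbf X}u)(x)=\mathbf C(x,t)u(\varphi_tx)$ for a cocycle $\mathbf C$ satisfying

$$\|\mathbf C(x,t)\|\le C\,J(x,t)\exp\int_0^t\psi(\varphi_{t'}x)\,dt',\qquad t\ge0. \tag{2.1}$$

The flat trace is the integral of the Schwartz kernel over the diagonal. Guillemin's formula [DZ, DG] states that for $t>0$

$$\operatorname{tr}^\flat e^{t\mathbf X}=\sum_\alpha\frac{\ell_\alpha^\#\operatorname{tr}\mathbf C_\alpha}{|\det(I-\mathcal P_\alpha)|}\,\delta(t-\ell_\alpha).$$

In the scalar case, let $a_\alpha$ be the coefficient in this formula, and let $m(\rho)$ be the multiplicity of the resonance $\rho$.

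In the zeta case, let $a_\alpha=\ell_\alpha^\#$, and let $m$ be as in §1.2. Differentiating $\det(I-y\,d\varphi_{\ell_\alpha})=(1-y)\det(I-y\mathcal P_\alpha)$ at $y=1$ gives

$$\sum_\alpha a_\alpha\,\delta(t-\ell_\alpha)=\sum_i(-1)^{i+\dim E^u+1}\,i\,\operatorname{tr}^\flat e^{t\mathbf X_i}. \tag{2.2}$$

The residues of the Laplace transform of a flat trace are the multiplicities of the resonances [DZ, DG]. Hence $m$ is the same linear combination of multiplicities.

In both cases $a_\alpha\asymp\ell_\alpha^\#\exp\int_\alpha\psi$. The periodic orbit formula for pressure therefore gives

$$\limsup_{k\to\infty}\frac1k\log\sum_\alpha a_\alpha^2\,\chi(\ell_\alpha-k)^2=2\gamma. \tag{2.3}$$

Our basic sums are

$$S_k(b)=\sum_\alpha a_\alpha\,\chi(\ell_\alpha-k)\,e^{-ib\ell_\alpha}.$$

### 2.2. Reduction to Matrices

Let $\boldsymbol\Delta\ge0$ be a fixed real connection Laplacian on the bundle in question.

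**Proposition 2.2** ([DZ, §3, in particular Prop. 3.4]; see [DG] for general bundles and potentials). *For every $N>0$ there are a Hilbert space $\mathcal H$, with $H^p\subset\mathcal H\subset H^{-p}$ for some $p\in\mathbb N$, and a cutoff $q\in C_c^\infty(\mathbb R;[0,1])$ equal to $1$ near $0$, with the following properties.*

*(i) Bounded families of pseudodifferential operators of order zero are bounded on $\mathcal H$. The resolvent $R(z)=(z-\mathbf X)^{-1}$ is meromorphic on $\mathcal H$ for $\operatorname{Re}z>-N-1$, with poles of finite rank. It equals $\int_0^\infty e^{-zt}e^{t\mathbf X}dt$ for large $\operatorname{Re}z$.*

*(ii) Put $q_\hbar=\hbar^{-1/2}q(\hbar^2\boldsymbol\Delta)$. For small $\hbar>0$, the inverse $R_\hbar(z)=(z-\mathbf X+q_\hbar^2)^{-1}$ exists on $\mathcal H$ and has norm at most $\hbar^{-C}$ in the box*

$$-N\le\operatorname{Re}z\le\hbar^{-1},\qquad|\operatorname{Im}z|\le\hbar^{-19/20}.$$

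In [DZ] the last bound is $O(1)$ for an $\hbar$-dependent norm. The weight defining that norm differs from the weight of $\mathcal H$ by a factor between $\hbar^{C}$ and $\hbar^{-C}$, which gives the form above.

The range of $q_\hbar$ has dimension $O(\hbar^{-d})$. On it, with the $L^2$ norm, define

$$F(z)=I-q_\hbar R_\hbar(z)q_\hbar.$$

This matrix is holomorphic in the box and has norm at most $\hbar^{-C}$. The resolvent identity gives

$$F^{-1}=I+q_\hbar Rq_\hbar,\qquad R-R_\hbar=Rq_\hbar^2R_\hbar=R_\hbar q_\hbar F^{-1}q_\hbar R_\hbar. \tag{2.4}$$

Since $F'=q_\hbar R_\hbar^2q_\hbar$, it follows that

$$\operatorname{tr}(R-R_\hbar)=(\log\det F)'. \tag{2.5}$$

Thus the zeros of $\det F$ in the box are the resonances, with multiplicity.

### 2.3. An Explicit Formula

We need the following variant of the local trace formula of [JZ].

**Proposition 2.3.** *Let $\beta'<\beta$. Suppose that $\{m\neq0\}$ is finite in $\{\operatorname{Re}z>\beta'\}$ and avoids the line $\operatorname{Re}z=\beta$. Then there is $C$ such that, for every $\delta\in(0,1)$ and uniformly for $|b|\le e^{\delta T}$,*

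$$S_T(b)=\sum_{\operatorname{Re}\rho>\beta}m(\rho)\int\chi(t-T)e^{(\rho-ib)t}dt+O_\delta\big(e^{(\beta+C\delta)T}\big).$$

*Proof.* Put $\phi(t)=\chi(t-T)e^{-ibt}$, $\hat\phi(z)=\int\phi(t)e^{zt}dt$, $\hbar=e^{-3\delta T}$ and $Y=e^{2\delta T}$. On vertical strips,

$$|\hat\phi(z)|\le C_j\,e^{T\operatorname{Re}z}(1+|\operatorname{Im}z-b|)^{-j}.$$

So when $\hat\phi$ is integrated against a function of size $e^{O(T)}$, the parts of a contour with $|\operatorname{Im}z|\ge Y$ contribute less than any exponential in $T$.

*Step 1: mollification.* Let $E=q(\eta^2\boldsymbol\Delta)$ with $\eta=e^{-C_0T}$. Then

$$\int\phi\,\operatorname{tr}(Ee^{t\mathbf X})\,dt=\iint\phi(t)\operatorname{tr}\big[\mathbf C(x,t)E(\varphi_tx,x)\big]\,dx\,dt.$$

For $|t-T|\le1$, the map $(x,t)\mapsto(\varphi_tx,x)$ has $C^2$ norm at most $e^{CT}$. It is uniformly transversal to the diagonal at closed orbits, because $(I-\mathcal P_\alpha)^{-1}$ is uniformly bounded. By the closing lemma it remains transversal wherever $\operatorname{dist}(\varphi_tx,x)\le e^{-C'T}$.

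Localize in charts and push $\phi\,\mathbf C\,dx\,dt$ forward by $\varphi_tx-x$. The result has a density near $0$ with Lipschitz norm $e^{O(T)}$. The kernel of $E$ is an approximate identity at scale $\eta$ with rapidly decaying tails. Hence the displayed quantity equals $\int\phi\operatorname{tr}^\flat e^{t\mathbf X}dt+O(\eta e^{CT})$.

Choose $\Lambda>0$ with $\|e^{t\mathbf X}\|_{H^j\to H^j}\le C_je^{\Lambda(j+1)t}$ for all $j\ge0$. Fix $C_0\ge\Lambda+4$ so large that the error above is $O(e^{\beta T})$. Then apply Proposition 2.2 with $N=dC_0+|\beta|+2$.

*Step 2: passage to the determinant.* Let $x_1=\Lambda(p+j+1)+1$, with $j$ to be chosen. Laplace inversion writes the mollified trace as

$$\frac1{2\pi i}\int_{\operatorname{Re}z=x_1}\hat\phi\,\operatorname{tr}(ER)\,dz.$$

Truncate this integral to $|\operatorname{Im}z|\le Y$ and use

$$ER=ER_\hbar+(R-R_\hbar)-(I-E)Rq_\hbar^2R_\hbar.$$

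The first term is holomorphic, with trace $O(\eta^{-d}\hbar^{-C})$. Moving its contour to $\operatorname{Re}z=-N$ bounds its contribution by $O(e^{(\beta+C\delta)T})$.

On the line $\operatorname{Re}z=x_1$, the resolvent is bounded on $H^{p+j}$. So the trace of the third term is $O(\hbar^{-C}(\eta/\hbar)^j)$, with $C$ independent of $j$. It contributes $O(e^{(C-j)T})$, which is $O(e^{\beta T})$ for large $j$.

By (2.5), what remains is

$$\frac1{2\pi i}\int_{x_1-iY}^{x_1+iY}\hat\phi\,(\log\det F)'\,dz.$$

*Step 3: moving the contour.* We have $\log|\det F|\le\hbar^{-d-1}$ in the box. By (2.4), $\log|\det F|\ge-\hbar^{-d-1}$ on $\operatorname{Re}z=x_1$. Apply Jensen's formula and the Borel–Carathéodory lemma [Ti, §3.9] in the disc of radius $x_1+N$ centred at $x_1+i\operatorname{Im}z$. For $\beta\le\operatorname{Re}z\le x_1$ and $|\operatorname{Im}z|\le Y$ this gives

$$(\log\det F)'(z)=\sum_\rho\frac1{z-\rho}+O(\hbar^{-d-1}).$$

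The sum runs over the $O(\hbar^{-d-1})$ zeros in the concentric disc of radius $x_1+N-1$.

In the zeta case, now form the linear combination (2.2). In both cases the remaining poles are the points of $\{m\ne0\}$. They keep a fixed distance from the line $\operatorname{Re}z=\beta$ and, for large $T$, from the horizontal segments at height $\pm Y$. Moving the contour to that line proves the claim. ∎

## 3. The Gaussian Field

The Cameron–Martin norm of $h^\bullet$ is given by

$$\|f\|_{\rm CM}^2=\sum_j(1+\lambda_j/2)^{s_j}\langle f,e_j\rangle^2.$$

By (1.1) it dominates every Sobolev norm up to a constant. For a signed measure $\mu$ on $M$, put

$$\|\mu\|_*=\mathbf E\big[\mu(h^\bullet)^2\big]^{1/2}=\sup_{\|f\|_{\rm CM}=1}\mu(f).$$

The noise distance of [DKS] is $\|\delta_x-\delta_y\|_*$. The next lemma shows that the field resolves all polynomially small scales at subexponential cost.

**Lemma 3.1.** *Fix $Q\ge1$ and put $r=T^{-Q}$. For large $T$ and every $y\in M$ there is $f_y\ge0$ with $\|f_y\|_{\rm CM}=1$ such that*

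$$f_y\ge e^{-\sqrt T}\ \text{ on }B(y,r/T),\qquad f_y+|\nabla f_y|\le e^{-cT^2}\ \text{ off }B(y,r).$$

*Proof.* Let $p_\tau$ be the kernel of $e^{\tau\Delta/2}$, with $\tau=r^2/T^2$. By (1.1), for every small $\delta>0$,

$$c\le\|p_\tau(y,\cdot)\|_{\rm CM}^2\le p_\tau(y,y)\sup_{\lambda\ge0}e^{C_\delta(1+\lambda)^\delta-\tau\lambda/2}\le\exp\big(C'_\delta\tau^{-2\delta}\big).$$

Choose $\delta$ so that $\tau^{-2\delta}\le T^{1/4}$, and let $f_y$ be the normalization of $p_\tau(y,\cdot)$. The first claim follows from the near-diagonal lower bound for the heat kernel [LY]. The second follows from the Gaussian upper bounds for the kernel and its gradient [DKS, §2]. ∎

## 4. Random Orbits

Fix an admissible $h_0$. Throughout, $\mathcal U$ is the set of smooth functions in a small $C^3$-ball around $h_0$, so that the hyperbolicity constants are uniform on $\mathcal U$. We identify the orientation bundles over $\mathcal U$ with that of $h_0$. We write $\pi:\mathcal M\to M$ for the footpoint map in (G) and for the identity in (T).

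### 4.1. Arcs and Their Dependence on the Field

We label orbit segments by measure spaces that do not depend on $h$. In each case the measure is denoted by $\nu$.

- *Closed arcs* are closed orbits, with counting measure. In (T) they do not move with $h$. In (G) they are labelled by the nontrivial free homotopy classes.
- *Open arcs in (T)* are the segments of $X_0$-orbits. They are labelled by initial point and duration $(x,t)$, with $d\nu=J_0(x,t)\,dx\,dt$, where $J_0$ is the unstable Jacobian of $X_0$.
- *Open arcs in (G)* are labelled by pairs $(y,y')$ of distinct points in the universal cover of $M$, modulo deck transformations, with $d\nu=dy\,dy'$.

For each $h$, an arc $\alpha$ is realized as an orbit segment $\alpha(t)$, $0\le t\le\ell_\alpha$, of $X_h$. If it is open, we denote its initial and final points by $x_\alpha^-$ and $x_\alpha^+$. Put

$$W_\alpha=\exp\int_\alpha\psi,\qquad\mu_\alpha(f)=\int_0^{\ell_\alpha}f(\pi\alpha(t))\,dt.$$

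For open arcs, $\alpha\mapsto(x_\alpha^-,\ell_\alpha)$ is a diffeomorphism onto $\mathcal M\times(0,\infty)$. Write $dx\,dt=\varrho_\alpha\,d\nu$ and $A_\alpha=\varrho_\alpha\mathbf C(x_\alpha^-,\ell_\alpha)$. Then

$$\int\phi(t)\,\langle e^{t\mathbf X}u,v\rangle_{L^2}\,dt=\int\phi(\ell_\alpha)\,\big\langle A_\alpha u(x_\alpha^+),v(x_\alpha^-)\big\rangle\,d\nu(\alpha). \tag{4.1}$$

To differentiate these objects, we embed $\mathcal M$ in a Euclidean space and the bundles in trivial bundles.

**Lemma 4.1.** *For every $j$ there is $p$ such that the following hold, uniformly for $h\in\mathcal U$ in a bounded subset of $H^p$ and for arcs with $\ell=\ell_\alpha\ge1/4$. Derivatives $D$ are taken with respect to $h\in H^p$.*

*(i) The derivatives up to order $j$ of $\ell_\alpha$ and $x_\alpha^\pm$ are $O((1+\ell)^p)$. Moreover,*

$$D\ell_\alpha(f)=\mu_\alpha(f),\qquad|Dx_\alpha^\pm(f)|\le C\int_0^\ell e^{-c\min(t,\ell-t)}\,|\nabla f(\pi\alpha(t))|\,dt,$$

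*where $c,C$ depend only on $\mathcal U$.*

*(ii) We have $a_\alpha=O(\ell W_\alpha)$ and $A_\alpha=O(W_\alpha)$. Their derivatives up to order $j$ are $O((1+\ell)^pW_\alpha)$. The weight $W_\alpha$ changes by a bounded factor when $h$ moves by at most $(1+\ell)^{-p}$.*

*Proof.* (i) In (T) the curve and its endpoints are fixed, and $\ell_\alpha$ is the integral of $e^h$ along an $X_0$-orbit. The claims are immediate.

In (G), parametrize the geodesics for nearby fields with constant speed on the fixed interval $[0,\ell]$. For a closed geodesic, require the starting point to lie on a fixed hypersurface orthogonal to the unperturbed geodesic. The linearized geodesic equation is the Jacobi operator $\mathcal L$, with Dirichlet or periodic boundary conditions.

On tangential fields $\mathcal L=\partial_t^2$. On normal fields, negative curvature gives $|Y|''\ge c^2|Y|-|\mathcal LY|$. The maximum principle therefore yields

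$$\|Y\|_{C^1}\le C(1+\ell)^2\big(\|\mathcal LY\|_\infty+|Y^{\rm tan}(0)|\big).$$

The geodesic depends smoothly on $h$ by the implicit function theorem. Let $Y_i$ be its $i$-th variation. Both $\mathcal LY_i$ and $Y_i^{\rm tan}(0)$ are polynomials with bounded coefficients in the lower variations and their first time derivatives. Induction gives polynomial bounds for all variations in $C^1$, and hence for the derivatives of the length and of the end directions.

The formula for $D\ell_\alpha$ is the first variation of length. Finally, the normal part of $\mathcal LY_1$ is the normal component of $\nabla f$. Pair this equation with a normal Jacobi field that has unit length at $0$ and vanishes at $\ell$. By comparison, that field has length at most $e^{-ct}$ at time $t$. This bounds $\nabla_tY_1^\perp(0)$, which is the variation of the initial direction. The other end is symmetric.

(ii) Along the arc, $\mathbf C$ and the exterior powers $\Lambda^id\varphi_t$ solve linear differential equations. By (i), the $h$-derivatives of their coefficients are polynomially bounded in $\ell$. Duhamel's formula expresses each derivative of the solution as a finite sum of iterated integrals. In these, the cocycle over consecutive subintervals alternates with derivatives of the coefficients. The bound (2.1) and the bound $\|\Lambda^id\varphi_t\|\le CJ$ are multiplicative up to constants. They therefore hold for the derivatives too, up to powers of $1+\ell$.

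It remains to treat the denominators.

- For closed arcs, $\det(I-\mathcal P_\alpha)$ is a linear combination of traces of exterior powers of $d\varphi_\ell$, and its modulus is $\asymp J$.
- In (G), $\varrho_\alpha=e^{nh(y')}/\mathcal J$, where $\mathcal J$ is the volume density in geodesic polar coordinates. It is a matrix coefficient of $\Lambda^{n-1}d\varphi_\ell$. Moreover $\mathcal J\asymp J$, since the vertical bundle is uniformly transversal to the weak stable and weak unstable bundles.
- In (T), $\varrho_\alpha=e^{h(x_\alpha^+)}/J_0$. Here $J_0\asymp J$, since both are comparable to the Jacobian of the same holonomy in a weak unstable leaf.

The bounds for $a_\alpha$ and $A_\alpha$ follow. The last claim holds because $J\asymp\|\Lambda^{\dim E^u}d\varphi_\ell\|$, and both the logarithm of this norm and $\int_\alpha V$ have polynomially bounded Lipschitz constants in $h$. ∎

### 4.2. Counting Arcs

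Fix a small $\varepsilon_0>0$, and choose a starting point on each closed arc. A *tube* is a set of arcs of one kind, any two of which have lengths within $\varepsilon_0$ and remain within distance $\varepsilon_0$ of each other. Uniformly for $h\in\mathcal U$,

$$\nu(\text{tube})\le C. \tag{4.2}$$

For closed arcs this is expansivity. For open arcs in (G), both endpoints in the universal cover range over balls of bounded radius. For open arcs in (T) it is the volume lemma of [BR].

Let $\gamma_0$ be the value of $\gamma$ at $h_0$.

**Lemma 4.2.** *Given $\varepsilon\in(0,1)$, we can shrink $\mathcal U$ so that the following hold uniformly for $h\in\mathcal U$.*

*(i) We have $|\gamma-\gamma_0|\le\varepsilon$, and for all $k\ge2$*

$$\int_{|\ell_\alpha-k|\le3/2}W_\alpha^2\,d\nu\le Ce^{2(\gamma_0+\varepsilon)k}.$$

*(ii) For every $\varepsilon'>0$ there is $Q$ with the following property for large $T$ and $r=T^{-Q}$. Let $\Gamma$ be a union of at most three orbit segments, each of length at most $2T$. Then the arcs with $1/2\le\ell_\alpha\le2T$ whose projections lie in the $2r$-neighbourhood of $\pi\Gamma$ have $\nu$-measure at most $e^{\varepsilon'T}$.*

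*Proof.* (i) Continuity of $\gamma$ follows from structural stability and the continuous dependence of $E^u$ on the flow.

By the definition of pressure, there are $t_0$ and a finite cover of $\mathcal M$ by compact sets $U_i$ such that, for the field $h_0$,

$$\max_{0\le t\le t_0}\operatorname{diam}\varphi_tU_i<\varepsilon_0,\qquad\sum_i\sup_{U_i}\exp\int_0^{t_0}2\psi\circ\varphi_t\,dt<e^{2(\gamma_0+\varepsilon)t_0}.$$

These strict inequalities persist near $h_0$. Sort the arcs by their itinerary through the $U_i$ at multiples of $t_0$, and by their length up to $\varepsilon_0$. Each class is a tube, so (4.2) gives the bound.

(ii) Extend the segments of $\Gamma$ by unit time at both ends, and in (G) add their time reversals. Call the result $\Gamma'$. We claim that every point of an arc $\alpha$ under consideration lies within $CTr$ of $\Gamma'$ in $\mathcal M$.

This is clear in (T). In (G), cut $\pi\Gamma$ into $O(T)$ pieces much shorter than the injectivity radius, and take a subarc of $\alpha$ of the same fixed length through the given point. By the pigeonhole principle, two points of this subarc at distance at least $c/T$ are $2r$-close to a single piece. The two short geodesics then have the same direction, up to sign and an error $CTr$. This proves the claim.

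Let $e^{\Lambda|t|}$ be a Lipschitz constant for $\varphi_t$, and put $L_0=\Lambda^{-1}(Q-2)\log T$. Orbits starting $CTr$ apart remain $O(1/T)$-close for time $L_0$. So each block of $\alpha$ of duration $L_0$ stays within $\varepsilon_0/2$ of the orbit of one of $CT$ fixed grid points on $\Gamma'$.

Record one grid point for each block, and record the length of $\alpha$ up to $\varepsilon_0$. Arcs with the same record form a tube. The number of records is at most $(CT)^{2T/L_0+2}$, which is below $e^{\varepsilon'T/2}$ for large $Q$ and $T$. ∎

## 5. Moment Inequalities for Orbit Sums

Fix $\varepsilon$ and $\mathcal U$ as in Lemma 4.2, and a set $\mathcal K\subset\mathcal U$ that is compact in $C^\infty(M)$. For each $\varepsilon$, countably many such sets cover the admissible fields up to a null set. It is therefore enough to prove almost sure statements on the event $\{h^\bullet\in\mathcal K\}$.

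Fix also $\delta\in(0,1)$. Let $T$ be a large integer, and let

$$2\le k\le T,\qquad e^{\delta T}\le B\le e^{T/\delta}.$$

We study the terms

$$Z_\alpha(b)=c_\alpha\,\tilde\chi(\ell_\alpha-k)\,e^{-ib\ell_\alpha},$$

evaluated at $h=h^\bullet$. Here $\tilde\chi(t)=e^{-xt}\chi(t)$, with $x$ in a bounded real interval. For closed arcs $c_\alpha=a_\alpha$. For open arcs $c_\alpha=\langle A_\alpha u(x_\alpha^+),v(x_\alpha^-)\rangle$, where $u,v$ are deterministic real sections with

$$\|u\|_{C^j}+\|v\|_{C^j}\le C_jB^{11j/10},\qquad j\ge0. \tag{5.1}$$

Note that $\overline{Z_\alpha(b)}=Z_\alpha(-b)$.

### 5.1. Decorrelation

Put $\sigma=B^{-1/2}$ and realize the field as

$$h=h'+\sigma h'',$$

where $h'/\sqrt{1-\sigma^2}$ and $h''$ are independent copies of $h^\bullet$. For a large $p$, let $\Theta\in[0,1]$ be a fixed smooth function of $\|h''\|_{H^p}^2/T^2$ that equals $1$ for $\|h''\|_{H^p}\le T$ and vanishes for $\|h''\|_{H^p}\ge2T$. By Fernique's theorem,

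$$\mathbf P[\Theta\ne1]\le e^{-cT^2}. \tag{5.2}$$

Call $h'$ *good* if its $H^p$-distance from $\mathcal K$ is at most $2\sigma T$. This holds whenever $h\in\mathcal K$ and $\Theta\neq0$.

We now condition on a good $h'$ and write $\mathbf E''$ for expectation over $h''$. The curves $\pi\alpha$, the measures $\mu_\alpha$, the weights $W_\alpha$ and the derivatives $Dx_\alpha^\pm$ are all evaluated at $h'$. By Lemma 4.1, on $\{\Theta\ne0\}$ only arcs in

$$\mathcal A_k=\{\alpha:\ |\ell_\alpha(h')-k|\le3/2\}$$

contribute, and

$$|Z_\alpha(b)|\le CT\,W_\alpha. \tag{5.3}$$

Also $\nu(\mathcal A_k)\le e^{CT}$.

**Lemma 5.1.** *Given $N$, the following holds for $p$ and then $T$ large enough. Let $\alpha_i\in\mathcal A_k$ be at most four arcs, and let $|b_i|\le B$. Suppose there is $f$ with $\|f\|_{\rm CM}=1$ such that*

$$\Big|\sum_ib_i\,\mu_{\alpha_i}(f)\Big|\ge B^{3/4},$$

*and, if the arcs are open, $|Dx_{\alpha_i}^\pm(f)|\le\sigma$ for all $i$. Then*

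$$\Big|\mathbf E''\Big[\Theta\prod_iZ_{\alpha_i}(b_i)\Big]\Big|\le e^{-NT}.$$

*Proof.* Write $h''=h^\perp+\xi f$, where $\xi$ is standard normal and independent of $h^\perp$, and fix $h^\perp$. Put $\vartheta=\sigma\sum_ib_i\mu_{\alpha_i}(f)$, so that $|\vartheta|\ge B^{1/4}$.

Fix $j$ and take $p$ from Lemma 4.1. Since $B\sigma^2=1$, that lemma gives the following bounds on the support of $\Theta$, for $\xi$-derivatives of orders $1,\dots,j$.

- The derivatives of $\sum_ib_i\ell_{\alpha_i}(h)-\vartheta\xi$ are $O(T^{C_j})$.
- The derivatives of $x_{\alpha_i}^\pm(h)$ are $O(T^{C_j}/B)$. For the first derivative we use the hypothesis on $Dx^\pm_{\alpha_i}(f)$, together with $\|h-h'\|_{H^p}\le2\sigma T$.

By (5.1) and Lemma 4.1(ii), the integrand is therefore $e^{-i\vartheta\xi}$ times a function whose derivatives up to order $j$ are $O(T^{C_j}B^{j/10}e^{CT})$. The constant in the exponential does not depend on $j$.

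Integrating by parts $j$ times against the Gaussian density gives $O(T^{C_j}e^{CT}B^{-3j/20})$. As $B\ge e^{\delta T}$, a large $j$ proves the claim. ∎

### 5.2. The Second Moment

**Proposition 5.2.** *Let $\varepsilon'>0$. For large $T$ and $B^{9/10}\le|b|\le B$,*

$$\mathbf E\Big[\Big|\int Z_\alpha(b)\,d\nu\Big|^2;\ h^\bullet\in\mathcal K\Big]\le B^{C_*}e^{\varepsilon'T}e^{2(\gamma_0+\varepsilon)k}.$$

*For closed arcs $C_*=0$. For open arcs $C_*$ depends only on $\mathcal U$.*

*Proof.* On $\{h\in\mathcal K\}$ the integral is $e^{O(T)}$. By (5.2), it suffices to bound $\mathbf E''[\Theta|\int Z_\alpha\,d\nu|^2]$ uniformly for good $h'$. Take $r=T^{-Q}$ from Lemma 4.2(ii), with $\varepsilon'/2$ in place of $\varepsilon'$.

For an open arc, let $\partial\alpha$ be the union of its initial and final portions of duration $\min(L,\ell_\alpha)$. Here $L=c^{-1}\log B$, with $c$ from Lemma 4.1(i). For a closed arc let $\partial\alpha$ be empty. Call $\alpha,\alpha'$ *partners* if $\pi\alpha$ lies in the $r$-neighbourhood of $\pi(\alpha'\cup\partial\alpha)$, and the same holds with the roles exchanged.

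Suppose that $\alpha,\alpha'$ are not partners. After exchanging them if necessary, some $y\in\pi\alpha$ has distance at least $r$ from $\pi(\alpha'\cup\partial\alpha)$. Lemma 3.1 gives

$$\mu_\alpha(f_y)\ge e^{-2\sqrt T},\qquad0\le\mu_{\alpha'}(f_y)\le e^{-cT^2}. \tag{5.4}$$

For open arcs, Lemma 4.1(i) bounds all four endpoint derivatives in the direction $f_y$ by $C(B^{-1}+e^{-cT^2})\le\sigma$. So Lemma 5.1 applies with frequencies $b$ and $-b$. These pairs contribute at most $e^{(2C-N)T}$ in total, and $N$ is arbitrary.

Next we count the partners $\alpha'$ of a given $\alpha$. For closed arcs, Lemma 4.2(ii) bounds their measure by $e^{\varepsilon'T/2}$.

For open arcs, first approximate the endpoints of $\alpha'$ by points of an $re^{-\Lambda L}$-net in $\mathcal M$. There are at most $B^{C_*}T^{C}$ choices. The orbit segments through the two net points follow $\partial\alpha'$ within distance $r$. Apply Lemma 4.2(ii) to the union of $\alpha$ and these two segments. The partners have measure at most $B^{C_*}T^Ce^{\varepsilon'T/2}$.

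The relation is symmetric. By (5.3) and $2W_\alpha W_{\alpha'}\le W_\alpha^2+W_{\alpha'}^2$, partners therefore contribute at most

$$B^{C_*}T^Ce^{\varepsilon'T/2}\int_{\mathcal A_k}W_\alpha^2\,d\nu.$$

Lemma 4.2(i) finishes the proof. ∎

### 5.3. The Fourth Moment and Large Values

**Proposition 5.3.** *Let $\varepsilon\le\delta/1000$ and $B=e^{\delta T}$. Almost surely on $\{h^\bullet\in\mathcal K\}$, for infinitely many $T$,*

$$\sup_{B^{9/10}\le b\le B}|S_T(b)|\ge e^{(\gamma-\varepsilon)T}.$$

*Proof.* We use closed arcs, with $k=T$ and $\tilde\chi=\chi$. Take $r$ from Lemma 4.2(ii) with $\varepsilon'=\varepsilon$. Split

$$|S_T(b)|^2=\sum_{\alpha,\alpha'}Z_\alpha(b)Z_{\alpha'}(-b)=\Sigma_0(b)+\Sigma_1(b),$$

where $\Sigma_0$ contains the pairs with noise distance $\|\mu_\alpha-\mu_{\alpha'}\|_*\le B^{-1/8}$. Both parts are real and even in $b$. By (5.4), the pairs in $\Sigma_0$ are partners. Hence, on $\{\Theta\ne0\}$,

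$$|\Sigma_0(b)|\le e^{(2\gamma_0+4\varepsilon)T}\qquad\text{for all }b.$$

Let $w(b)=B^{-1}(1-|b|/B)_+$ and $I=[B^{9/10},B]$. The function $w$ has integral one and a nonnegative Fourier transform. Since all $a_\alpha$ are positive, $\int\Sigma_0w$ is at least the sum of its diagonal terms. Therefore

$$\sup_I|S_T|^2\ge\sum_\alpha a_\alpha^2\,\chi(\ell_\alpha-T)^2-2B^{-1/10}e^{(2\gamma_0+4\varepsilon)T}-2\Big|\int_I\Sigma_1w\,db\Big|. \tag{5.5}$$

Expand $\mathbf E''[\Theta(\int_I\Sigma_1w)^2]$ as a sum over quadruples $\alpha_1,\dots,\alpha_4$ and an integral over $b,b'\in I$. By Lemma 5.1, a term is negligible unless

$$\big\|b(\mu_{\alpha_1}-\mu_{\alpha_2})+b'(\mu_{\alpha_3}-\mu_{\alpha_4})\big\|_*<B^{3/4}. \tag{5.6}$$

This condition has two consequences.

First, $\|\mu_{\alpha_1}-\mu_{\alpha_2}\|_*>B^{-1/8}$. So for a fixed quadruple and fixed $b'$, condition (5.6) confines $b$ to an interval of length $2B^{7/8}$. Such an interval has $w$-measure at most $2B^{-1/8}$.

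Second, the sets $\pi(\alpha_1\cup\alpha_3)$ and $\pi(\alpha_2\cup\alpha_4)$ are within Hausdorff distance $r$. Otherwise some point $y$ of one set is $r$-far from the other. Since $b$, $b'$ and $f_y$ are nonnegative, testing with $f_y$ would bound the norm in (5.6) from below by

$$B^{9/10}e^{-2\sqrt T}-2Be^{-cT^2}>B^{3/4}.$$

By Lemma 4.2(ii), each pair $(\alpha_1,\alpha_3)$ thus admits at most $e^{2\varepsilon T}$ pairs $(\alpha_2,\alpha_4)$, and conversely. As in the previous proof, we conclude that

$$\mathbf E''\Big[\Theta\Big(\int_I\Sigma_1w\Big)^2\Big]\le CT^4B^{-1/8}e^{2\varepsilon T}\Big(\sum_{\mathcal A_T}W_\alpha^2\Big)^2+e^{-NT}\le B^{-1/8}e^{(4\gamma_0+8\varepsilon)T}.$$

Now combine Chebyshev's inequality with (5.2) and (5.5). On $\{h\in\mathcal K\}$, outside an event of exponentially small probability,

$$\sup_I|S_T|^2\ge\sum_\alpha a_\alpha^2\,\chi(\ell_\alpha-T)^2-e^{(2\gamma_0-\delta/50)T}.$$

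This inequality involves only $h$. By the Borel–Cantelli lemma it almost surely holds for all large $T$. The claim follows from (2.3) and $\gamma\ge\gamma_0-\varepsilon$. ∎

## 6. Resonances: Gap, Sharpness and Applications

We use the results of Section 5 simultaneously for all rational values of $\varepsilon$ and $\delta$. These parameters may therefore be chosen after the realization of the field.

### 6.1. The Resonance-Free Region

**Proposition 6.1.** *For each operator $\mathbf X$ of §2.1, the following holds almost surely. For every $\beta>\gamma$, only finitely many resonances have $\operatorname{Re}z\ge\beta$. On a suitable space $\mathcal H$, the resolvent is polynomially bounded for large $|\operatorname{Im}z|$ in each strip $\beta\le\operatorname{Re}z\le x_1$.*

*Proof.* Put $x_0=\gamma_0+2\varepsilon$. Take any integer $x_1>x_0+1$ so large that $\|e^{t\mathbf X}\|_{L^2\to L^2}\le Ce^{(x_1-1)t}$ on $\mathcal U$. There are no resonances to the right of $x_1$.

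Let $B=e^{\delta T}$ and $\hbar=B^{-11/10}$. Our mollifier is $I+K_T$, where

$$K_T(z)=\sum_{k=0}^T\int_0^\infty\chi(t-k)\,e^{-zt}\,q_\hbar e^{t\mathbf X}q_\hbar\,dt.$$

In this proof, the exponents in bounds of the form $B^C$ never depend on $\delta$.

*Step 1: the mollifier is polynomially bounded.* Consider the normalized real eigensections of $\boldsymbol\Delta$ with eigenvalue $O(\hbar^{-2})$. After multiplication by $\hbar^d$ they satisfy (5.1). By (4.1), Proposition 5.2 with $\varepsilon'=\delta$ applies to the matrix entries of each summand with $k\ge2$. The other two summands are $O(\hbar^{-1})$. Consequently

$$\mathbf E\big[\|K_T(z)\|^2;\ h^\bullet\in\mathcal K\big]\le B^C$$

for $\gamma_0+\varepsilon\le\operatorname{Re}z\le x_1+1$ and $B^{9/10}\le|\operatorname{Im}z|\le B$.

Integrate over this region, and apply Markov's inequality and the Borel–Cantelli lemma. By the mean value inequality, almost surely $\|K_T\|\le B^C$ for all large $T$ on the two rectangles

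$$x_0\le\operatorname{Re}z\le x_1,\qquad B/100\le|\operatorname{Im}z|\le B-1.$$

*Step 2: the mollifier approximately inverts $F$.* Fix such a realization, and apply Proposition 2.2 with $N>|x_0|$. The rectangles lie in its box. On them, the matrix

$$G=F(I+K_T)-I$$

is holomorphic and bounded by $B^C$. On their right edges, (2.4) gives $G=F(K_T-q_\hbar Rq_\hbar)$. The difference involves only times $t\ge T$, so $\|G\|\le B^Ce^{-T}$ there.

Let $z_0$ satisfy $x_0+\varepsilon\le\operatorname{Re}z_0\le x_1$ and $B/10\le|\operator{Im}z_0|\le B/2$. Consider

$$\exp\Big((z-z_0)^2+T\,\frac{z-x_0}{x_1-x_0}\Big)\,G(z).$$

This is bounded by $B^C$ on the vertical edges. It is also bounded by $B^C$ on the horizontal edges, thanks to the factor $e^{-cB^2}$. The maximum principle gives

$$\|G(z_0)\|\le\exp\Big(C\delta T-\frac{\varepsilon T}{x_1-x_0}\Big).$$

Choose $\delta$ so small that this tends to zero. Then $F(z_0)$ is invertible, with inverse bounded by $B^C$. By (2.4), $R(z_0)$ exists and satisfies a bound of the same form.

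As $T$ runs through the integers, the intervals $[B/10,B/2]$ cover a half-line. Since $x_0+\varepsilon\le\gamma+4\varepsilon$ and $\varepsilon$ is arbitrary, the proof is complete. ∎

### 6.2. Sharpness

*Proof of Theorems 1.1 and 1.2.* In the scalar case $\gamma=\frac12P(2V-2\Upsilon)$, and in the zeta case $\gamma=\kappa/2$. By Proposition 6.1, the set $\{m\ne0\}$ is finite in $\{\operatorname{Re}z>\beta\}$ for every $\beta>\gamma$.

Suppose that it is also finite in $\{\operatorname{Re}z>\beta'\}$ for some $\beta'<\gamma$. Choose $\beta\in(\beta',\gamma)$ as in Proposition 2.3. For $e^{9\delta T/10}\le b\le e^{\delta T}$, integration by parts shows that the finitely many main terms in that proposition are smaller than any exponential in $T$. Hence

$$S_T(b)=O\big(e^{(\beta+C\delta)T}\big)$$

throughout this range, with $C$ independent of $\delta$. For small $\delta$ this contradicts Proposition 5.3. ∎

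### 6.3. Counting Closed Orbits

*Proof of Theorem 1.3.* We are in the zeta case. By decreasing $\beta>\kappa/2$, we may assume that $\beta<\kappa$ and that $\zeta$ has no zero or pole on $\operatorname{Re}z=\beta$. Choose $\beta_1\in(\kappa/2,\beta)$ so that there is none in $\beta_1\le\operatorname{Re}z\le\beta$ either.

Compare the positive measure $\omega_k$ with the real measure $\bar\omega_k$, where

$$\omega_k=\chi(t-k)\,d\Psi(t),\qquad\bar\omega_k=\chi(t-k)\sum_{\operatorname{Re}\rho>\beta}m(\rho)e^{\rho t}\,dt.$$

Regard both as measures on $\mathbb R/2\pi\mathbb Z$. The Fourier coefficients of $\omega_k$ are $S_k(b)$, $b\in\mathbb Z$. Denote those of $\bar\omega_k$ by $\bar S_k(b)$. The density of $\bar\omega_k$ is $O(e^{\kappa k})$.

Selberg's trigonometric majorants and minorants [Mon, Ch. 1] give, for every interval $U$,

$$|\omega_k(U)-\bar\omega_k(U)|\le Ce^{(\kappa-1/\delta)k}+C\sum_{|b|\le e^{k/\delta}}\frac{|S_k(b)-\bar S_k(b)|}{1+|b|}.$$

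By Proposition 2.3, the terms with $|b|\le e^{\delta k}$ contribute $O(ke^{(\beta_1+C\delta)k})$.

For the remaining terms, $\bar S_k(b)$ is negligible. Proposition 5.2, with $T=k$, $B=|b|$ and $\varepsilon'=\varepsilon$, gives

$$\mathbf E\big[|S_k(b)|;\ h^\bullet\in\mathcal K\big]\le e^{(\gamma_0+2\varepsilon)k}.$$

By Markov's inequality and the Borel–Cantelli lemma, these terms almost surely contribute $O(e^{(\gamma_0+3\varepsilon)k})$. This is $O(e^{(\kappa/2+4\varepsilon)k})$.

For small $\delta$ and $\varepsilon$ the total is $O(e^{\beta k})$. Summing over $k\le t+1$ proves the formula for $\Psi$. Iterated orbits contribute $O(t^2e^{\kappa t/2})$ to $\Psi(t)$, so partial summation gives the formula for $\Pi$.

Finally, $-\zeta'(z)/\zeta(z)=z\int_0^\infty e^{-zt}\Psi(t)\,dt$. An expansion of $\Psi$ with error exponent $\beta<\kappa/2$ would leave only finitely many zeros and poles in $\{\operatorname{Re}z>\beta\}$. This contradicts Theorem 1.2. ∎

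### 6.4. Exponential Mixing

*Proof of Theorem 1.4.* If a transitive Anosov flow is not mixing, all its periods lie in a discrete subgroup of $\mathbb R$. Its zeta function then has infinitely many poles on $\operatorname{Re}z=\kappa$ [PP]. Theorem 1.2 excludes this, so the flow and its SRB measure are mixing [BR].

By [BL], the only resonance of $X$ with $\operatorname{Re}z\ge0$ is then $0$. It is simple, with residue $u\mapsto\mathsf m(u)1$. In particular $\mathsf m\in\mathcal H^*$.

Apply Proposition 6.1 with $V=0$. By decreasing $\beta$ we may assume that $\beta<0$ and that no resonance lies on $\operatorname{Re}z=\beta$. For $z_1=\beta-1$ and smooth $u$,

$$R(z)u=\sum_{i<j}\frac{(X-z_1)^iu}{(z-z_1)^{i+1}}+\frac{R(z)(X-z_1)^ju}{(z-z_1)^j}.$$

The finite sum has inverse Laplace transform $O(e^{\beta t})$. For large $j$, the last term is $O(|z|^{-2})$ in $\mathcal H$ throughout the strip, as $|z|\to\infty$. Its inversion contour can therefore be moved to $\operatorname{Re}z=\beta$.

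Thus $e^{tX}u$ equals the sum of the residues of $e^{zt}R(z)u$ in $\{\operatorname{Re}z>\beta\}$, up to an error $O(e^{\beta t}\|u\|_{C^p})$ in $\mathcal H$ for some $p$. Multiplying by $v$ and applying $\mathsf m$ gives the theorem. ∎
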